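\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{table}{section}
\numberwithin{equation}{section}

\newcommand{\Pclass}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\EXP}{\mathrm{EXP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\leqm}{\leq^{\mathrm{p}}_{\mathrm{m}}}
\newcommand{\leqT}{\leq^{\mathrm{p}}_{\mathrm{T}}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\pair}[1]{\langle #1\rangle}

\title{Cook and Karp Reductions Within NP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

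\begin{abstract}
Ladner, Lynch, and Selman conjectured in 1975 that if $\Pclass\neq\NP$, then
polynomial-time Turing (Cook) and many-one (Karp) reducibility differ on $\NP$.
We show that this conjecture is false relative to an oracle, and that the two
notions of $\NP$-completeness can coincide as well. Relative to one oracle, all
of the following hold:
\begin{itemize}
\item Subexponentially secure one-way permutations exist.
\item Turing and many-one reducibility coincide on $\NP$.
\item All Turing-complete sets for $\NP$ are isomorphic to each other,
  many-one complete, and many-one autoreducible.
\end{itemize}

\noindent
Hardness for nondeterministic circuits does give separations. With no oracle,
we show:
\begin{itemize}
\item If the polynomial-time hierarchy does not collapse, then Turing and
  many-one reducibility differ on $\NP$. In fact, for every $k\geq2$, some
  $k$-tt reduction between $\NP$ sets cannot be replaced by a $(k-1)$-T
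  reduction.
\item If there is a polynomial-time computable demi-bit, then there is a
  tt-complete set for $\NP$ that is not many-one complete.
\end{itemize}
\end{abstract}

\section{Introduction}

A Cook reduction may ask many questions and compute with the answers. A Karp
reduction asks one question and must return its answer. Ladner, Lynch, and
Selman \cite{LLS75} separated these reducibilities on exponential-time sets
and conjectured that $\Pclass\neq\NP$ implies that they differ on $\NP$. Just as
old is the question of whether every Cook-complete set for $\NP$ is
Karp-complete. For $\EXP$ the two completeness notions are known to differ
\cite{Wat87}.

For $\NP$, the known separations assume much more than $\Pclass\neq\NP$. Selman
\cite{Sel79} separated the reducibilities on $\NP$ assuming
$\mathrm{E}\neq\mathrm{NE}$. Lutz and Mayordomo \cite{LM96} separated the
completeness notions under the Measure Hypothesis, and pointed out that this is
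not known to follow from traditional hypotheses. Later separations use
genericity \cite{AB00}, hard accepting computations on unary inputs
\cite{PS02}, bi-immunity \cite{PS04}, one-way permutations together with a
separation of triple-exponential classes \cite{GHP10}, or a hard
double-exponential search problem \cite{MPV14}. Each of these assumes hardness
on almost every input, or hardness of a problem that can be written in unary.

The study of autoreducibility depends on the same hypotheses. Nontrivial
m-complete sets for $\NP$ are m-autoreducible \cite{GOPSZ07}. Hitchcock and
Shafei \cite{HS16} showed that if $\NP$ contains a p-generic set, then there
are complete sets under more general reductions that separate many notions of
autoreducibility. It is natural to ask whether $\Pclass\neq\NP$, or the
existence of one-way functions, is enough for any of these results. To our
knowledge, no oracle was known that rules out a relativizing proof of the Cook
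versus Karp separations from $\Pclass\neq\NP$.

We construct such an oracle (Theorem \ref{th:main}). Relative to it there are
one-way permutations secure against circuits of size $2^{n^{0.99}}$, and yet
every Turing reduction between nontrivial $\NP$ sets can be replaced by a
many-one reduction. All T-complete sets for $\NP$ are isomorphic and
m-autoreducible. Thus no relativizing argument proves the conjecture of Ladner,
Lynch, and Selman, separates Cook from Karp completeness, or gives any of the
separations in \cite{HS16}, even from one-way permutations. The oracles of
Fenner, Fortnow, and Kurtz \cite{FFK96} and Rogers \cite{Rog97} for the
Isomorphism Conjecture \cite{BH77} concern sets that are already m-complete.

The construction writes many-one reductions into the oracle. The difficulty is
to do this without making the problems easy, when nothing is known about the
target set $B$. The minimax theorem gives a distribution on $B$ and a
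distribution on its complement that are about as hard to tell apart as $B$ is
to decide. To reduce $A$ to $B$, we map each input to an independent sample
from the appropriate distribution. A small circuit cannot tell which
distribution was used. A circuit large enough to tell could have decided $B$,
and hence $A$, by itself. In both cases the new reduction can be simulated.

Relative to our oracle $\NP=\coNP$. Our other two theorems show that a collapse
of this kind is necessary, and they give new unrelativized separations. First,
if $\NP\not\subseteq\coNP/\poly$, then Cook and Karp reducibility differ on
$\NP$, as do $k$-tt and $(k-1)$-T reducibility for every $k\geq2$
(Theorem \ref{th:PH}). So the conclusion of the conjecture holds unless the
polynomial-time hierarchy collapses. Second, if random instances of some $\NP$
problem are almost always negative but are hard to refute nondeterministically,
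then Cook and Karp completeness differ (Theorem \ref{th:refute}). Rudich's
demi-bits \cite{Rud97}, when computable in polynomial time, supply such a
problem. This hypothesis concerns random instances only.
Table \ref{table:results} lists the results.

Several ingredients come from earlier work. The minimax argument is the one
used for Impagliazzo's hard-core lemma \cite{Imp95}. Replacing negative
instances by positive ones in a simulation is in the spirit of Gentry and Wichs
\cite{GW11}. We handle nonuniform adversaries by presampling
\cite{Unr07,CDGS18}. Theorem \ref{th:PH} combines the covering argument of
Fortnow and Santhanam \cite{FS11}, in its nondeterministic form \cite{DvM14},
with delayed diagonalization \cite{Lad75}. Extractors were combined with
demi-bits, for a different purpose, by Ren, Wang, and Zhong \cite{RWZ25}.

Section \ref{sec:prelim} fixes notation and proves two lemmas. The oracle is
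built in Section \ref{sec:oracle}. Sections \ref{sec:PH} and \ref{sec:refute}
contain the separations, and Section \ref{sec:conclusion} lists open questions.

\begin{table}[ht!]
\begin{center}
\begin{tabular}{|p{4.2cm}|p{7.6cm}|c|}
\hline
hypothesis & result & notes\\
\hline\hline
$\Pclass\neq\NP$, or one-way permutations &
no relativizing proof separates T from m, either on $\NP$ or for
$\NP$-completeness & Theorem \ref{th:main}\\
\hline
$\NP\not\subseteq\coNP/\poly$ &
on $\NP$, $k$-tt differs from $(k-1)$-T, and tt differs from btt &
Theorem \ref{th:PH}\\
\hline
Refutation Hypothesis, or demi-bits &
some tt-complete set for $\NP$ is not m-complete & Theorem \ref{th:refute}\\
\hline
\end{tabular}
\caption{What each hypothesis gives for Cook versus Karp reductions.}
\label{table:results}
\end{center}
\end{table}

\section{Preliminaries}\label{sec:prelim}

Let $\Sigma=\{0,1\}$. Logarithms are base 2. We write $A[x]$ for the
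characteristic function of $A$, and $A_{\leq n}$ for $A\cap\Sigma^{\leq n}$. A
set is \emph{nontrivial} if it and its complement are nonempty.

All reductions run in polynomial time. The abbreviations m, T, and tt stand for
many-one, Turing, and truth-table. The prefix $k$ allows at most $k$ queries,
and btt means $k$-tt for some constant $k$ \cite{LLS75}. A set is
\emph{m-autoreducible} if it m-reduces to itself by a function without fixed
points. We call an m-reduction \emph{strong} if it is one-to-one and
length-increasing, and its inverse is computable in polynomial time, with value
$\bot$ outside the range. Berman and Hartmanis \cite{BH77} proved that two sets
with strong reductions to each other are polynomial-time isomorphic. Their
proof relativizes.

Relative to an oracle, reductions and isomorphisms also have access to the
oracle. The query tape of a $\PSPACE$ machine counts toward its space bound.

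An \emph{$X$-circuit} is a Boolean circuit that may have gates for the oracle
$X$. Its size is its number of wires, including inputs and outputs. A circuit
of size $s$ therefore asks at most $s$ queries, each of length at most $s$.
There are $2^{O(s\log s)}$ circuits of size at most $s$. A string
$w\in\Sigma^{\leq L}$ is given to a circuit by its \emph{code} $w10^{L-|w|}$,
and the code of $\bot$ is $0^{L+1}$. For a set $B$ regarded as a subset of
$\Sigma^{\leq L}$, let $\CC^X(B)$ be the least size of an $X$-circuit that
decides $B$ on $\Sigma^{\leq L}$.

An \emph{$X$-game} is a pair $\Gamma=(G,V)$ of $X$-circuits, and its size is the
sum of their sizes. A circuit $C$ \emph{wins} on the random string $r$ if
$V(r,C(G(r)))=1$. The game is \emph{$s$-broken relative to $X'$} if some
$X'$-circuit of size at most $s$ wins with probability at least $1/s$ over
uniform $r$. For example, the \emph{inversion game} of a permutation $\pi_n$ of
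$\Sigma^n$ has $G(r)=\pi_n(r)$, and $V(r,x)=1$ if $x=r$. A polynomial-time
family $(\pi_n)$ is an \emph{$s(n)$-secure one-way permutation} if, for all
large $n$, this game is not $s(n)$-broken.

The first lemma is a worst-case form of the hard-core lemma \cite{Imp95}.

\begin{lemma}\label{le:core}
Let $X$ be an oracle, $L\geq1$, and $B$ a nonempty proper subset of
$\Sigma^{\leq L}$. There are an integer $u\geq1$, a distribution $\calY$ on $B$,
and a distribution $\calN$ on $\Sigma^{\leq L}\setminus B$ such that
\begin{enumerate}
\item $|\Pr[C(\calY)=1]-\Pr[C(\calN)=1]|\leq1/u$ for every $X$-circuit $C$ of
  size at most $u$, and
\item $\CC^X(B)=O(u^3L)$, with an absolute constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Distributions satisfying the first condition exist for $u=1$. They do not exist
if $u\geq\max(2,\CC^X(B))$. Take the largest $u$ for which they exist, and put
$v=u+1$.

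Consider the zero-sum game in which one player picks $y\in B$ and
$z\in\Sigma^{\leq L}\setminus B$, the other picks an $X$-circuit $C$ of size at
most $v$ and a sign $\xi=\pm1$, and the second player receives
$\xi(C(y)-C(z))$. Its value exceeds $1/v$, since otherwise the marginals of the
first player's optimal strategy would satisfy the first condition for $v$. By
the minimax theorem there is a distribution on $(C,\xi)$ such that
$p(w)=\mathbb{E}[\xi C(w)]$ satisfies $p(y)-p(z)>1/v$ for all such $y$ and $z$.
By Hoeffding's inequality, the average of some $O(v^2L)$ samples is within
$1/(3v)$ of $p$ on all of $\Sigma^{\leq L}$. Comparing this average with a fixed
threshold decides $B$ with a circuit of size $O(v^3L)$.
\end{proof}

The second lemma is a form of presampling \cite{Unr07,CDGS18}. Its proof is
the maximality argument of \cite{GLMWZ16,CDGS18}. A \emph{restriction} $\rho$
prescribes the values of a function at $|\rho|$ points. We also write $\rho$
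for the event that the function takes these values.

\begin{lemma}\label{le:presample}
Let $F$ be a random function between finite sets, with any distribution. Let
$E$ be a property of $F$ with $\Pr[E]\geq2^{-S}$, and let $T\geq1$. There is a
restriction $\rho$ with $|\rho|\leq ST$ and $\Pr[E\wedge\rho]>0$ such that
\[ \Pr[D\mid E,\rho]\leq2\Pr[D\mid\rho] \]
for every event $D$ decided by an algorithm that adaptively reads at most $T$
values of $F$. The algorithm may use independent random bits and unlimited time.
\end{lemma}
\begin{proof}
Among restrictions of positive probability, choose $\rho$ to maximize
$\Pr[E\mid\rho]\,2^{-|\rho|/T}$. Comparison with the empty restriction gives
$|\rho|\leq ST$ and $\Pr[E\mid\rho]>0$. If $|\tau|\leq T$ and
$\Pr[\rho\wedge\tau]>0$, then maximality gives
$\Pr[E\mid\rho,\tau]\leq2\Pr[E\mid\rho]$. By Bayes' rule,
$\Pr[\tau\mid E,\rho]\leq2\Pr[\tau\mid\rho]$. Once the algorithm's random bits
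are fixed, $D$ is a disjoint union of such restrictions $\tau$, one for each
accepting computation. Sum over these and average over the random bits.
\end{proof}

\section{Collapsing Reducibilities Relative to an Oracle}\label{sec:oracle}

We now state the main result.

\begin{theorem}\label{th:main}
For every $\gamma\in(0,1)$ there is an oracle relative to which the following
hold.
\begin{enumerate}
\item There is a $2^{n^\gamma}$-secure one-way permutation. In particular,
  $\Pclass\neq\NP$.
\item If $A,B\in\PSPACE$, $B$ is nontrivial, and $A\leqT B$, then $A\leqm B$.
\item All $\mathrm{T}$-complete sets for $\NP$ are polynomial-time isomorphic,
  $\mathrm{m}$-complete, and $\mathrm{m}$-autoreducible.
\item $\NP=\PSPACE$.
\end{enumerate}
\end{theorem}

This will follow from a more general statement: any oracle can be extended so
that the reducibilities collapse while its hard games stay hard.

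\begin{theorem}\label{th:extend}
Let $Z\subseteq0\Sigma^*$ and $\epsilon>0$. There is an oracle $O$ with
$O\cap0\Sigma^*=Z$ and the following properties.
\begin{enumerate}
\item[(a)] Let $s\geq2$ be an integer. If a $Z$-game of size at most $s$ is
  $s$-broken relative to $O$, then it is $2^{(\log s)^{1+\epsilon}}$-broken
  relative to $Z$.
\item[(b)] If $A,B\in\PSPACE^O$, $B$ is nontrivial, and $A\leqT B$ relative to
  $O$, then $A\leqm B$ relative to $O$.
\item[(c)] If $A,B\in\PSPACE^O$ and $\CC^O(B_{\leq n})\geq2^{n^\beta}$ for some
  $\beta>0$ and all large $n$, then there is a strong reduction from $A$ to $B$
  relative to $O$.
\end{enumerate}
\end{theorem}

For instance, take $Z=\emptyset$. If factoring is hard on average for circuits
of subexponential size, then it remains so relative to $O$.

The main step adds one finite piece of one reduction. In the next lemma, a
circuit relative to $(X,F,F')$ has gates for $X$ and gates that evaluate $F$ and
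$F'$ on codes.

\begin{lemma}\label{le:layer}
There is an absolute constant $a$ for which the following holds. Let $X$ be an
oracle, $1\leq m\leq L$, and $\ell\geq\max(L^4,a)$. Let
$A\subseteq\Sigma^{\leq m}$, let $B$ be a nonempty proper subset of
$\Sigma^{\leq L}$, and suppose that
\begin{equation}\label{eq:active}
\CC^X(A)\leq\ell\cdot\CC^X(B).
\end{equation}
Then there are functions $F:\Sigma^{\leq m}\to\Sigma^{\leq L}$ and
$F':\Sigma^{\leq L}\to\Sigma^{\leq m}\cup\{\bot\}$ with these properties.
\begin{enumerate}
\item $A[x]=B[F(x)]$ for all $x\in\Sigma^{\leq m}$.
\item If $\CC^X(B)\geq(2^m\ell)^a$, then $F$ is one-to-one, $|F(x)|>m$ for all
  $x$, and $F'$ is the inverse of $F$.
\item For every integer $s\geq\ell$, each $X$-game of size at most $s$ that is
  $s$-broken relative to $(X,F,F')$ is $s^a$-broken relative to $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
All implied constants in this proof are absolute, and $a$ is chosen last.
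Apply Lemma \ref{le:core} to $B$ to obtain $u$, $\calY$, and $\calN$. Choose the
values $F(x)$ independently, from $\calY$ if $x\in A$ and from $\calN$ if
$x\notin A$. Property 1 always holds.

Say that $B$ is \emph{wide} if $u\geq2^{4m}\ell^2$. If $B$ is wide, let $F'(y)$
be the least preimage of $y$ under $F$, or $\bot$ if there is none. If $B$ is
not wide, let $F'$ be constantly $\bot$.

Suppose $B$ is wide. A circuit of size $O(L)\leq u$ tests equality with any
fixed string, and each string has probability 0 under one of $\calY$ and
$\calN$. Hence
\begin{equation}\label{eq:spread}
\Pr[F(x)=y]\leq1/u\qquad\text{for all $x$ and $y$}.
\end{equation}
The probability that $F$ has a collision, or a value of length at most $m$, is
then at most $2^{2m+3}/u<1/4$. Since $\CC^X(B)=O(u^3L)$, the premise of
property 2 implies that $B$ is wide when $a$ is large enough. So property 2
fails with probability less than $1/4$.

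For property 3, fix $s\geq\ell$, a circuit $C$ of size at most $s$, and an
$X$-game $\Gamma$ of size at most $s$ that is not $s^a$-broken relative to $X$.
Let $E$ be the event, over the choice of $F$, that $C$ wins $\Gamma$ with
probability at least $1/s$. We claim that
\begin{equation}\label{eq:claim}
\Pr[E]<2^{-s^3}.
\end{equation}
For each $s\geq\ell$ there are at most $2^{s^2}$ pairs $(\Gamma,C)$, and
$\sum_{s\geq\ell}2^{s^2-s^3}<1/4$. So the claim implies that some $F$ has all
three properties.

Suppose \eqref{eq:claim} is false. We will show that $\Gamma$ is
$s^{O(1)}$-broken relative to $X$, a contradiction for large $a$. Let $b\geq4$
be an absolute constant, to be fixed in Case 2 below.

If $B$ is wide and $u<s^b$, then $2^m\leq s^{b/4}$. The complete tables of $F$
and $F'$ then fit in a circuit of size $s^{O(1)}$, and we are done by taking any
$F$ that satisfies $E$. From now on we assume that either $B$ is not wide or
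$u\geq s^b$.

Apply Lemma \ref{le:presample} with $S=s^3$ and $T=s+1$ to obtain a restriction
$\rho$ with $|\rho|\leq s^5$. Conditioned on $\rho$, the values of $F$ outside
the domain of $\rho$ are still independent and have their original
distributions.

We first remove the queries to $F'$. Let $C_\rho$ simulate $C$ as follows. At
each moment, call $x$ \emph{known} if it is in the domain of $\rho$ or if $F(x)$
has already been queried. If $B$ is wide, $C_\rho$ answers a query $F'(y)$ by
the least known preimage of $y$, or by $\bot$ if there is none. If $B$ is not
wide, it answers $\bot$, and the simulation is exact.

In the wide case, the computations of $C$ and $C_\rho$ agree unless for some $x$
the following event $D_x$ occurs: $C_\rho$ meets the query $F'(F(x))$ while $x$
is not known. This event is decided by reading $s+1$ values of $F$. Until $x$
becomes known, the computation of $C_\rho$ does not depend on $F(x)$. So
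\eqref{eq:spread} gives $\Pr[D_x\mid\rho]\leq s/u$. Using $2^m\leq u^{1/4}$ and
$u\geq s^4$, we obtain
\[
\Pr[\exists x\ D_x\mid E,\rho]\leq2^{m+1}\cdot\frac{2s}{u}
\leq\frac{4s}{u^{3/4}}\leq\frac{1}{2s}.
\]
Whether or not $B$ is wide, it follows that
$\Pr[C_\rho\text{ wins}\mid E,\rho]\geq1/(2s)$. Lemma \ref{le:presample} now
gives
\begin{equation}\label{eq:win}
\Pr[C_\rho\text{ wins}\mid\rho]\geq\frac1{4s}.
\end{equation}

The experiment in \eqref{eq:win} can be run without $F$. Draw independent
samples $y_1,\ldots,y_s$ from $\calY$ and $z_1,\ldots,z_s$ from $\calN$. Call a
query $F(x)$ \emph{new} if $x$ is not known. Answer the $t$th new query $F(x)$ by
$y_t$ if $x\in A$, and by $z_t$ otherwise. Answer the other queries from $\rho$
and the earlier answers. It remains to eliminate the test $x\in A$.

\emph{Case 1: $u<s^b$.} By \eqref{eq:active} and Lemma \ref{le:core},
$\CC^X(A)=O(\ell u^3L)=s^{O(1)}$. Fix samples for which the winning probability
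is at least $1/(4s)$. Hardwiring these samples, $\rho$, and a circuit for $A$
gives an $X$-circuit of size $s^{O(1)}$ that wins with this probability.

\emph{Case 2: $u\geq s^b$.} For $0\leq t\leq s$, let $H_t$ be the experiment in
which the first $t$ new queries are answered as above, and for $t'>t$ the
$t'$th new query is answered by $y_{t'}$. Then $H_s$ is the experiment in
\eqref{eq:win}, and $H_0$ never consults $A$.

To compare $H_t$ with $H_{t-1}$, fix the random string $r$ of the game and all
samples except $y_t$ and $z_t$. This determines the computation up to the $t$th
new query $F(x)$. If there is no such query, or if $x\in A$, the two experiments
agree. Otherwise this query is answered from $\calN$ in $H_t$ and from $\calY$ in
$H_{t-1}$. In both experiments the outcome is the same function of that answer.
This function is computed by an $X$-circuit of size $s^{O(1)}$, which hardwires
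$r$, $\rho$, the earlier answers, and $y_{t+1},\ldots,y_s$. The exponent does
not depend on $b$, so we may choose $b$ to make this size at most $s^b\leq u$.
By Lemma \ref{le:core}, the winning probabilities in $H_t$ and $H_{t-1}$ differ
by at most $1/u$.

The winning probability in $H_0$ is therefore at least
$1/(4s)-s/u\geq1/(8s)$. Hardwiring $\rho$ and the best samples
$y_1,\ldots,y_s$ again gives an $X$-circuit of size $s^{O(1)}$ that wins with
this probability. This proves \eqref{eq:claim} and the lemma.
\end{proof}

Each use of Lemma \ref{le:layer} costs a polynomial loss in security. We space
the uses so that a circuit of size $s$ can reach only a small multiple of
$\log\log s$ of them.

\begin{proof}[Proof of Theorem \ref{th:extend}]
Let $(U_i,V_i)_{i\geq1}$ list all pairs of deterministic oracle machines, each
pair appearing infinitely often. At index $i$ we make the machines reject
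whenever they would use more than $n^i+i$ space on an input of length $n$. Every
pair of sets in $\PSPACE^O$ is then $(L(U_i^O),L(V_i^O))$ for infinitely many
$i$.

Let $a_1\geq2$ be an absolute constant, specified in the proof of (a). Choose
distinct primes $d_i\geq\max(4i^2,a)$ growing so quickly that
\[ \sum_{i\geq1}\frac1{\log d_i}\leq\frac{\epsilon}{\log a_1}. \]
For $i,k\geq1$ put
\[
m_{i,k}=2^{d_i^{\,k}},\qquad L_{i,k}=m_{i,k}^{\,i},\qquad
\ell_{i,k}=m_{i,k}^{\,d_i}=m_{i,k+1}.
\]
The numbers $\ell_{i,k}$ are distinct. List them in increasing order as
$\ell_1<\ell_2<\cdots$. Since $\ell_{i,k}\leq s$ implies
$k\leq(\log\log s)/\log d_i$, we have
\begin{equation}\label{eq:count}
|\{j:\ell_j\leq s\}|\leq\frac{\epsilon\log\log s}{\log a_1}
\qquad\text{for all $s\geq2$}.
\end{equation}

We start with $O_0=Z$. At stage $j$ we add some strings of length $\ell_j$ that
begin with 1. Let $\ell=\ell_j=\ell_{i,k}$, $m=m_{i,k}$, $L=L_{i,k}$, and
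$X=O_{j-1}$. Consider the finite sets
\[ L(U_i^X)_{\leq m}\qquad\text{and}\qquad L(V_i^X)_{\leq L}. \]
Call stage $(i,k)$ \emph{active} if they satisfy the hypotheses on $A$ and $B$ in
Lemma \ref{le:layer}. If the stage is not active, set $O_j=O_{j-1}$.

If it is active, take functions $F=F_{i,k}$ and $F'=F'_{i,k}$ from the lemma.
We encode them using strings $1cyp0\cdots0$ of length $\ell$. Here $c$ is a bit,
$y\in\Sigma^{L+1}$ is the code of a string $w$, and $p$ is a position in a code,
written with a fixed number of bits. For $c=0$, we add this string if
$|w|\leq m$ and bit $p$ of the code of $F(w)$ is 1. For $c=1$, we add it if bit
$p$ of the code of $F'(w)$ is 1. The result is $O_j$.

Let $O=\bigcup_jO_j$. Both $F_{i,k}$ and $F'_{i,k}$ can be evaluated with oracle
$O$ in time polynomial in $\ell_{i,k}$. The oracles $O$ and $O_{j-1}$ agree on
all strings shorter than $\ell_j$. The machines considered at stage $j$ ask
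queries of length at most $L^i+i<\ell_j$. Hence the two finite sets used at that
stage are exactly $L(U_i^O)_{\leq m}$ and $L(V_i^O)_{\leq L}$.

\emph{Proof of (a).} Suppose $s\geq\ell_j$ and a $Z$-game of size at most $s$ is
$s$-broken relative to $O_j$. We claim that it is $s^{a_1}$-broken relative to
$O_{j-1}$, for an absolute constant $a_1$. This is trivial if stage $j$ is not
active. Otherwise, an $O_j$-gate can be simulated with gates for $O_{j-1}$, $F$,
and $F'$ at polynomial cost. A $Z$-gate can be simulated by an $O_{j-1}$-gate and
a test of the first bit. The claim follows from property 3 of
Lemma \ref{le:layer}.

Now suppose the game is $s$-broken relative to $O$, and let
$J=|\{j:\ell_j\leq s\}|$. A circuit of size $s$ cannot distinguish $O$ from
$O_J$. Applying the claim for $j=J,J-1,\ldots,1$ shows that the game is
$s^{a_1^J}$-broken relative to $Z$. By \eqref{eq:count},
$a_1^J\leq(\log s)^\epsilon$. This proves (a).

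\emph{Proof of (b).} Let $M$ be the Turing reduction from $A$ to $B$. Choose an
index $i$ for the pair $(A,B)$ such that, for large $m$, the machine $M$ runs in
time $m^i$ on inputs of length at most $m$. Consider stage $(i,k)$ for large
$k$, with $m,L,\ell,X$ as above. On inputs of length at most $m$, the machine
$M$ asks at most $L$ queries, all of length at most $L$. Its queries to $O$ are
answered correctly by $X$. Thus
\[
\CC^X(A_{\leq m})\leq O(L^3)+L\cdot\CC^X(B_{\leq L})
\leq\ell\cdot\CC^X(B_{\leq L}).
\]
Also $B_{\leq L}$ is a nonempty proper subset of $\Sigma^{\leq L}$. So there is
a $k_0$ such that stage $(i,k)$ is active for every $k\geq k_0$. Define
\begin{equation}\label{eq:f}
f(x)=F_{i,k}(x),\quad\text{where $k\geq k_0$ is least with $m_{i,k}\geq|x|$}.
\end{equation}
Then $A[x]=B[f(x)]$. If $k>k_0$, then $m_{i,k-1}<|x|$, and so
$\ell_{i,k}<|x|^{d_i^2}$. Hence $f$ is computable in polynomial time relative to
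$O$.

\emph{Proof of (c).} Choose an index $i\geq2/\beta$ for $(A,B)$, and consider
stage $(i,k)$ for large $k$. An $X$-gate of fan-in less than $\ell$ is an
$O$-gate. One of larger fan-in is an $O$-gate together with a test of the first
bit. Therefore
\[ \CC^X(B_{\leq L})=\Omega(\CC^O(B_{\leq L}))=\Omega(2^{m^2}). \]
This exceeds both $(2^m\ell)^a$ and $\CC^X(A_{\leq m})=2^{O(m)}$. So for all $k$
from some $k_0$ on, stage $(i,k)$ is active and the conclusion of property 2 of
Lemma \ref{le:layer} holds.

Define $f$ by \eqref{eq:f}. Each $F_{i,k}$ with $k\geq k_0$ is one-to-one, and
its values have lengths in $(m_{i,k},m_{i,k+1}]$. These intervals are disjoint,
so $f$ is one-to-one and length-increasing. To invert $f$ on $y$, find
$k\geq k_0$ with $m_{i,k}<|y|\leq L_{i,k}$, compute $x=F'_{i,k}(y)$, and check
that $f(x)=y$. Return $\bot$ if any step fails. This takes polynomial time
because $\ell_{i,k}<|y|^{d_i}$.
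\end{proof}

We take $Z$ to encode random permutations. Gennaro and Trevisan \cite{GT00}
proved that these are one-way against circuits. The version we need follows
quickly from Lemma \ref{le:presample}.

\begin{lemma}\label{le:base}
There is an oracle $Z\subseteq0\Sigma^*$ relative to which there is a
$\lfloor2^{n/6}\rfloor$-secure one-way permutation.
\end{lemma}
\begin{proof}
Choose independent uniformly random permutations $\pi_n$ of $\Sigma^n$. Let $Z$
consist of the strings $0\pair{x,p}$ such that bit $p$ of $\pi_{|x|}(x)$ is 1.
Fix a large $n$, the permutations at all other lengths, and a circuit $C$ of
size at most $s=\lfloor2^{n/6}\rfloor$. Let $E$ be the event that $C$ inverts
$\pi_n$ on at least a $1/s$ fraction of $\Sigma^n$.

Suppose $\Pr[E]\geq2^{-s^3}$. Whether $C$ inverts an independent uniform string
$y$ is decided by reading $s+1$ values of $\pi_n$. So Lemma \ref{le:presample}
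gives $\rho$ with $|\rho|\leq2s^4$ and $\Pr[C\text{ inverts }y\mid\rho]\geq1/(2s)$.
Conditioned on $\rho$, however, the rest of $\pi_n$ is a uniformly random
bijection. For $C$ to invert $y$, either $y$ is in the range of $\rho$ or one of
the other values read equals $y$. This has probability at most
\[ \frac{2s^4}{2^n}+\frac{s+1}{2^n-2s^4-s}=O(s^{-2}), \]
a contradiction. A union bound over $C$ shows that security fails at length $n$
with probability at most $2^{s^2-s^3}$. By the Borel--Cantelli lemma, almost
every $Z$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose $\epsilon>0$ with $\gamma(1+\epsilon)<1$. Take $Z$ and $(\pi_n)$ from
Lemma \ref{le:base}, and let $O$ be given by Theorem \ref{th:extend}. The
inversion game of $\pi_n$ is a $Z$-game of polynomial size. If it were
$2^{n^\gamma}$-broken relative to $O$ for infinitely many $n$, then by (a) it
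would be $2^{o(n)}$-broken relative to $Z$ for those $n$. This proves the first
statement. The second statement is (b).

We now work relative to $O$. Let
\[ H=\{\pair{y,p}:\text{bit $p$ of $\pi_{|y|}^{-1}(y)$ is 1}\}, \]
a set in $\NP$. Suppose $B\in\PSPACE$ and $H\leqT B$. For some constant $c$ and
all large $n$, the reduction turns a circuit for $B_{\leq n}$ into a circuit
that inverts $\pi_t$, where $t=\lfloor n^{1/c}\rfloor$. The size grows by a
factor polynomial in $n$. Hence $\CC^O(B_{\leq n})\geq2^{n^\beta}$ for some
$\beta>0$ and all large $n$. By (c), every set in $\PSPACE$ has a strong
reduction to $B$.

Taking $B=H$ gives $\NP=\PSPACE$. Every T-complete set for $\NP$ is also such a
set $B$, so it is m-complete. Any two of these sets have strong reductions to
each other, so they are isomorphic \cite{BH77}. Finally, a strong reduction from
$B$ to itself is length-increasing, so it is an m-autoreduction.
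\end{proof}

The proof places each piece of a reduction beyond the query lengths of the
machines that define the two sets. This is why it applies to $\NP$ and $\PSPACE$
but not to $\EXP$, where the completeness notions differ relative to every
oracle.

\section{Separating Reducibilities Under a Stronger Hypothesis}\label{sec:PH}

Next we show that the conclusion conjectured by Ladner, Lynch, and Selman does
follow from $\NP\not\subseteq\coNP/\poly$. This hypothesis holds unless the
polynomial-time hierarchy collapses to its third level \cite{Yap83}. For a set
$B$, define
\[
\OR_k(B)=\{\pair{x_1,\ldots,x_k}:|x_1|=\cdots=|x_k|\text{ and some }x_i\in B\}.
\]
This set is $k$-tt reducible to $B$, and it is in $\NP$ if $B$ is.

\begin{theorem}\label{th:PH}
If $\NP\not\subseteq\coNP/\poly$, then there is a nontrivial set $B\in\NP$ such
that for every $k\geq2$, the set $\OR_k(B)$ is not $(k-1)$-$\mathrm{T}$
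reducible to $B$.
\end{theorem}
\begin{proof}
Let $S=\{0^j1x:j\geq0,\ x\in\SAT\}$. This set is $\NP$-complete, and adding
leading zeros to a string does not change its membership. Let $\sigma(n)$ be the
least size of a nondeterministic circuit that accepts exactly
$\Sigma^n\setminus S$. The function $\sigma$ is computable, and by hypothesis it
is not polynomially bounded.

We first define a slowly growing function $g$. Consider a procedure with stages
$e=2,3,\ldots$. Stage $e$ searches for an $n\geq e$ with $\sigma(n)>n^{e^2}$, and
then idles for $n$ steps. Every stage ends. Let $g(n)$ be the stage in progress
at step $n$. Then $g\geq2$ is nondecreasing, unbounded, and computable in time
polynomial in $n$. If stage $e$ finds $n$, then $g(n)\leq e$. Therefore
\begin{equation}\label{eq:slow}
\sigma(n)>n^{g(n)^2}\qquad\text{for infinitely many $n$}.
\end{equation}

Put $s_0=2$ and $s_{j+1}=s_j^{\,g(s_j)}$, and let $\Lambda=\{s_j:j\geq0\}$.
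Membership of $n$ in $\Lambda$ is decidable in time polynomial in $n$. Hence
\[ B=\{w\in S:|w|\in\Lambda\} \]
is in $\NP$, and it is nontrivial.

Suppose $M$ is a $(k-1)$-T reduction from $\OR_k(B)$ to $B$. Let $s=s_j$ for a
large $j$. On $k$-tuples of strings of length $s$, all queries of $M$ are shorter
than $s_{j+1}$, because $g$ is unbounded. A query whose length is not in
$\Lambda$ has answer no. Every other query has length at most $s$, so it can be
padded to an equivalent instance of $S$ of length exactly $s$.

Call a list of strings \emph{negative} if none of them is in $S$. Consider the
following nondeterministic procedure on a list of $k$ strings of length $s$. It
simulates $M$, guessing the answers to the queries whose lengths are in
$\Lambda$. It verifies each guessed yes by guessing a witness. It aborts unless
$M$ rejects within its time and query bounds. Otherwise it outputs the padded
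queries for which it guessed no. The output has at most $k-1$ strings, all of
length $s$, and the following hold.
\begin{enumerate}
\item If the input is negative, then some path has a negative output.
\item If some path has a negative output, then the input is negative. This is
  because all guesses on that path are correct.
\end{enumerate}

Since the strings do not get longer, we can iterate. Given a list of $t=ks$
strings of length $s$, repeatedly replace $k$ of them by an output of the
procedure, until fewer than $k$ remain. The iterated procedure runs in
nondeterministic time polynomial in $s$ and has the same two properties. It has
fewer than $2^t$ possible outputs.

We now apply the covering argument of \cite{FS11}. Let
$V\subseteq\Sigma^s\setminus S$ be nonempty. Each tuple in $V^t$ has a negative
output, so some negative list $\tau$ is an output for at least $(|V|/2)^t$ of
these tuples. At least half of the strings in $V$ occur in such a tuple. Start
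with $V=\Sigma^s\setminus S$, remove these strings, and repeat. We obtain at most
$s+1$ negative lists such that every $w\in\Sigma^s\setminus S$ occurs in a tuple
that has one of them as an output.

A nondeterministic circuit with these lists hardwired can guess a tuple that
contains its input $w$, and a path that outputs one of the lists. By the second
property, it accepts exactly $\Sigma^s\setminus S$. Thus $\sigma(s_j)\leq s_j^c$
for some constant $c$ and all large $j$. For $s_j<n\leq s_{j+1}$, padding gives
\[ \sigma(n)=O(s_{j+1}^{\,c})=O(n^{cg(n)}). \]
Since $g$ tends to infinity, this contradicts \eqref{eq:slow}.
\end{proof}

\begin{corollary}
If the polynomial-time hierarchy does not collapse, then $\leqT$ and $\leqm$
differ on $\NP$. So do $\mathrm{tt}$- and $\mathrm{btt}$-reducibility.
\end{corollary}
\begin{proof}
For the first statement use $\OR_2(B)$. For the second, the disjoint union of
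all the sets $\OR_k(B)$ is in $\NP$ and is tt-reducible to $B$. A btt-reduction
from it to $B$ would contradict Theorem \ref{th:PH} for large $k$.
\end{proof}

The proof relativizes, with a relativized complete set in place of $\SAT$. So
$\NP\subseteq\coNP/\poly$ holds relative to every oracle that makes $\leqT$ and
$\leqm$ coincide on $\NP$.

\section{Separating Completeness Under an Average-Case Hypothesis}
\label{sec:refute}

The set $B$ in Theorem \ref{th:PH} has large gaps and is not complete. To
separate the completeness notions, we assume hardness for nondeterministic
circuits on random instances.

The \emph{Refutation Hypothesis} asserts that there are $R\in\NP$ and
$\delta\in(0,1)$ such that the following hold for all large $n$.
\begin{enumerate}
\item[(R1)] $R$ contains at most a $2^{-n^\delta}$ fraction of $\Sigma^n$.
\item[(R2)] Every nondeterministic circuit of size at most $2^{n^\delta}$ that
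  accepts no string in $R\cap\Sigma^n$ accepts less than half of $\Sigma^n$.
\end{enumerate}
A natural candidate is 3-SAT with a large constant ratio of clauses to
variables. For that problem (R1) is elementary, and (R2) is a nondeterministic,
subexponential form of Feige's hypothesis \cite{Fei02}.

We use the extractors of Guruswami, Umans, and Vadhan \cite{GUV09}. For
min-entropy $2n$ and error $1/4$, they extract $n$ bits from a source of length
$N$ using a seed of length $O(\log N)$. Only the following consequence is needed.

\begin{lemma}[\cite{GUV09}]\label{le:disperser}
For $2\leq2n\leq N$ there are $D=N^{O(1)}$ and a function
$h:\Sigma^N\times\{1,\ldots,D\}\to\Sigma^n$, computable uniformly in time
polynomial in $N$, with the following property. If $Q\subseteq\Sigma^N$ and
$|Q|\geq2^{2n}$, then the values $h(z,j)$ with $z\in Q$ cover at least $3/4$ of
$\Sigma^n$.
\end{lemma}

\begin{theorem}\label{th:refute}
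If the Refutation Hypothesis holds, then there is a $\mathrm{tt}$-complete set
for $\NP$ that is not $\mathrm{m}$-complete.
\end{theorem}
\begin{proof}
Let $R$ and $\delta$ be as in the hypothesis, and put
$n(N)=\lceil(\log N)^{2/\delta}\rceil$. For a string $z$ of length $N$, take $h$
from Lemma \ref{le:disperser} with $n=n(N)$, and let
\[ c(z)=|\{j:h(z,j)\in R\}|. \]
For the finitely many $z$ to which the lemma does not apply, let $c(z)=0$. Define
\[ W(z)=2c(z)+\SAT[z],\qquad B=\{\pair{z,k}:W(z)\geq k\}. \]
A lower bound on $W(z)$ can be verified by guessing witnesses, so $B\in\NP$.
Polynomially many nonadaptive queries to $B$ determine $W(z)$, and its parity is
$\SAT[z]$. Hence $B$ is tt-complete.

Call $\pair{z,k}$ \emph{tight} if $k=2c(z)+1$. For any other pair, membership in
$B$ is determined by $c(z)$ and $k$. Suppose that $f$ is an m-reduction from $R$
to $B$. We show that $f$ must produce tight pairs for many different $z$, and
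then use these pairs to refute short instances of $R$.

Fix a large $m$, and let $x$ be uniform in $\Sigma^m$. For some constant $e$ we
have $|f(x)|\leq m^e$. Call $z$ \emph{heavy} if $f(x)$ has first component $z$
with probability at least $2^{-m^{\delta/2}}$, and \emph{light} otherwise.

Consider a deterministic circuit that stores $R$ at all lengths up to $n(m^e)$,
and stores each heavy $z$ together with $\SAT[z]$. It can decide whether
$f(x)\in B$ unless $f(x)$ is a tight pair with a light first component. Let it
accept $x$ whenever it determines that $f(x)\notin B$. Its size is
\[ 2^{(\log m)^{O(1)}}+2^{m^{\delta/2}}m^{O(1)}\leq2^{m^\delta}, \]
and it accepts no string in $R$. By (R1) and (R2), with probability at least
$1/3$ we have $x\notin R$ and $f(x)$ is tight with a light first component.

It follows that for some length $N\leq m^e$, the set
\[
G=\{x\in\Sigma^m\setminus R: f(x)=\pair{z,k}\text{ is tight, $z$ is light, and }
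|z|=N\}
\]
has density $\mu\geq1/(3(m^e+1))$. Lightness implies
$\mu\leq2^N2^{-m^{\delta/2}}$, so $N\geq m^{\delta/3}$. Put $n=n(N)$ and
$q=\lceil2^{2n+1}/\mu\rceil$. Note that $q\leq2^{(\log m)^{O(1)}}$.

Identify $\Sigma^m$ with the field of order $2^m$, and identify $1,\ldots,q$ with
distinct field elements. For random field elements $\alpha$ and $\beta$, the
strings $x_i=\alpha i+\beta$, for $1\leq i\leq q$, are uniform and pairwise
independent. We bound three probabilities.
\begin{itemize}
\item Some $x_i$ is in $R$ with probability at most $q2^{-m^\delta}$, by (R1).
\item There are $i\neq i'$ such that $x_i,x_{i'}\in G$ and $f(x_i),f(x_{i'})$
  have the same first component with probability at most
  $q^22^{-m^{\delta/2}}$, by lightness.
\item Fewer than $2^{2n}$ indices $i$ have $x_i\in G$ with probability at most
  $4/(q\mu)$, by Chebyshev's inequality.
\end{itemize}
The sum is less than 1. Fix $\alpha$ and $\beta$ for which none of these events
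occurs. Then no $x_i$ is in $R$, and the set $Q$ of first components of the
pairs $f(x_i)$ with $x_i\in G$ has at least $2^{2n}$ elements.

Now define a nondeterministic circuit on inputs $w\in\Sigma^n$, with $\alpha$ and
$\beta$ hardwired.
\begin{enumerate}
\item Guess $i\leq q$. Check that $f(x_i)$ has the form $\pair{z,2r+1}$ with
  $|z|=N$ and $r\leq D$.
\item Guess a set $J$ of $r$ seeds, and verify with witnesses that
  $h(z,j)\in R$ for all $j\in J$.
\item Accept if $w=h(z,j)$ for some seed $j\notin J$.
\end{enumerate}
Since $x_i\notin R$, we have $W(z)\leq2r$, and so $c(z)\leq r$. Thus on a path
that passes the checks, $J$ contains every seed $j$ with $h(z,j)\in R$. The
circuit therefore accepts no string in $R$.

On the other hand, if $x_i\in G$ then $r=c(z)$, so a suitable $J$ exists. The
circuit thus accepts every string outside $R$ of the form $h(z,j)$ with
$z\in Q$. By Lemma \ref{le:disperser} and (R1), it accepts at least a
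$3/4-2^{-n^\delta}\geq1/2$ fraction of $\Sigma^n$. Its size is
\[ m^{O(1)}=N^{O(1)}\leq2^{(\log N)^2}\leq2^{n^\delta}. \]
Since $n$ tends to infinity with $m$, this contradicts (R2).
\end{proof}

A \emph{demi-bit} \cite{Rud97} is a family of functions
$b:\Sigma^v\to\Sigma^{v+1}$ such that, for some $\epsilon>0$ and all large $v$,
no nondeterministic circuit of size at most $2^{v^\epsilon}$ accepts at least a
$2^{-v^\epsilon}$ fraction of $\Sigma^{v+1}$ while rejecting the whole range of
$b$. Rudich allowed $b$ to be computed by polynomial-size circuits. We need it
to be uniform.

\begin{corollary}
If there is a polynomial-time computable demi-bit, then there is a
$\mathrm{tt}$-complete set for $\NP$ that is not $\mathrm{m}$-complete.
\end{corollary}
\begin{proof}
We derive the Refutation Hypothesis by the stretching argument of Tzameret and
Zhang \cite{TZ24}. Let $t=\lfloor\sqrt n\rfloor$. Put a string of length $n$ in
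$R$ if each of its first $t$ blocks of length $t$ is in the range of $b$. Then
$R\in\NP$, and its density is at most $2^{-t}$. Take
$\delta<\min(\epsilon,1)/2$, so that (R1) holds.

Suppose a circuit $C$ violates (R2). Fix the bits after the first $t$ blocks so
that it still accepts at least half of its inputs. For $0\leq i\leq t$, let
$T_i$ be the set of tuples of $t$ blocks that $C$ accepts after their first $i$
blocks are replaced by some strings in the range of $b$. Then $T_0$ has density
at least $1/2$ and $T_t$ is empty. So some $T_{i-1}\setminus T_i$ has density at
least $1/(2t)$. Fix all blocks but the $i$th so that this remains true.

Membership in $T_i$ does not depend on block $i$, so all remaining tuples lie
outside $T_i$. Hence the values of block $i$ that put the tuple in $T_{i-1}$ lie
outside the range of $b$. They have density at least $1/(2t)$, and they are
accepted by a nondeterministic circuit of size $2^{n^\delta}+n^{O(1)}$. For
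large $n$ this contradicts the security of $b$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Several questions remain.

If the polynomial-time hierarchy is infinite, must Cook and Karp completeness
differ? Theorem \ref{th:PH} settles the corresponding question for
reducibilities, but not for complete sets. We do not know an oracle relative to
which the completeness notions coincide and $\NP\neq\coNP$. Since the proof of
Theorem \ref{th:refute} relativizes, the Refutation Hypothesis would have to
fail relative to such an oracle.

Can the security in Theorem \ref{th:main} be raised to $2^{\Omega(n)}$? Our loss
comes from applying Lemma \ref{le:layer} once for each stage that the adversary
can reach.

Do the autoreducibility separations of \cite{HS16} follow from the Refutation
Hypothesis? By Theorem \ref{th:main}, they have no relativizing proof from
subexponentially secure one-way permutations alone.

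\end{document}
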